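# An exact solution of the flat log-gamma polymer and the flat KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Fredholm Pfaffian formula for the Laplace transform of the point-to-line log-gamma polymer. We deduce its GOE Tracy–Widom limit with an explicit first correction and the exact rate $n^{-2/3}$. We also obtain a convergent finite-time formula for the KPZ equation with flat initial data.

## 1. Background and results

Let $a\in(0,\infty)^n$. For $i,j\ge1$ with $i+j\le n+1$, take independent weights $W_{ij}$ with $1/W_{ij}\sim\mathrm{Gamma}(a_i+a_{n+1-j},1)$. Put
$$Z_n=\sum_\pi\prod_{(i,j)\in\pi}W_{ij},\qquad L(a;r)=\mathbb E\,e^{-rZ_n},$$
where $\pi$ runs over directed paths from $(1,1)$ to the line $i+j=n+1$. For even $n$ this is the $(\boldsymbol\alpha,\boldsymbol\beta,0)$-polymer of Bisi's thesis [B].

### Previous results

- Bisi and Zygouras [B, BZ] wrote $L$, for even $n$, as an integral of orthogonal Whittaker functions and as an $n$-fold contour integral. They obtained asymptotics only at zero temperature. A Fredholm formula and the GOE limit at positive temperature are part of the first open problem of [B].
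- Calabrese and Le Doussal [CL] derived a Fredholm Pfaffian for the flat KPZ equation by the non-rigorous replica method. Grange [G] did the same for this polymer.
- Ortmann, Quastel and Remenik [OQR] proved a Pfaffian formula for flat ASEP, but for a transform that does not determine the law.
- Rigorous solutions are known in half-space, for point-to-point polymers [IMS] and point-to-line polymers [BW].
- Zhang [Z] proved that the homogeneous log-gamma polymer converges to the directed landscape, whose point-to-line value has the GOE law. This gives neither a rate nor a finite-size formula.

To my knowledge, the three theorems below are new.

### New results

All contours are oriented upward, **every contour integration includes a factor $1/(2\pi i)$**, and $(c)$ denotes the line $\Re z=c$. Fix $\delta=2/5$ and define
$$S(z)=\prod_{i<j}\frac{z_i-z_j}{z_i+z_j},\qquad T(z)=\prod_{i<j}\frac{\sin\pi(z_i-z_j)}{\sin\pi(z_i+z_j)},$$
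$$\tau_{\mathcal C}[w]=1+\sum_{k\ge1}\frac1{k!}\int_{\mathcal C^k}S(z)T(z)\prod_{i=1}^kw(z_i)\,dz_i .$$
Here $\mathcal C=\{x(y)+iy\}$, where $x:\mathbb R\to(0,\frac12)$ is continuous, piecewise linear, and equal to a constant $x_\infty>1/(2n+2)$ for large $|y|$.

**Theorem 1.** Let $n\ge1$, $a\in(0,\infty)^n$, $r>0$ and $x(0)<\min a_j$. Then
$$L(a;r)=\tau_{\mathcal C}[w],\qquad w(z)=\Gamma(-2z)\,r^{2z}\prod_{j=1}^n\frac{\Gamma(a_j-z)}{\Gamma(a_j+z)},$$
and the series converges absolutely. If $x_\infty=\delta$, it equals the Fredholm Pfaffian
$$1+\sum_{p\ge1}\frac1{p!}\int_{\mathbb R_+^p}\operatorname{Pf}\left[\begin{pmatrix}\mathsf k&\partial_2\mathsf k\\ \partial_1\mathsf k&\partial_1\partial_2\mathsf k\end{pmatrix}(x_i,x_j)\right]_{i,j=1}^p dx,\tag{1}$$
where
$$\mathsf k(x,y)=\iint_{\mathcal C^2}\frac{\sin\pi(z-z')}{\sin\pi(z+z')}w(z)w(z')e^{-xz-yz'}dz\,dz'+\int_{\mathcal C}w(z)(e^{-xz}-e^{-yz})\,dz.$$

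Next let all $a_j$ equal a fixed $a>0$. Let $\Psi$ be the digamma function and $F_1$ the GOE Tracy–Widom distribution function. Set
$$\varepsilon=(-n\Psi''(a))^{-1/3},\qquad X_n=2\varepsilon\big(\log Z_n+n\Psi(a)\big),\qquad \kappa=\frac{\Psi^{(4)}(a)}{60\,\Psi''(a)}>0,$$
$$F_{1,n}(s)=F_1(s)-\kappa\varepsilon^2\big(s^2F_1'(s)+2F_1''(s)\big).$$

**Theorem 2.** There are $C,n_0$, depending only on $a$, such that for $n\ge n_0$, $1\le\ell\le\log n$, $s\ge-\ell$ and $j=0,1$,
$$\Big|\frac{d^j}{ds^j}\big(\mathbb P(X_n\le s)-F_{1,n}(s)\big)\Big|\le n^{-1}e^{C\ell^{3/2}}.\tag{2}$$
Moreover, $\sup_{s\in\mathbb R}|\mathbb P(X_n\le s)-F_{1,n}(s)|\le n^{-1}e^{C\sqrt{\log n}}$. Consequently
$$\sup_{s\in\mathbb R}|\mathbb P(X_n\le s)-F_1(s)|\asymp n^{-2/3}.$$

**Theorem 3.** Let $\mathcal Z$ be the mild solution of $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\xi\mathcal Z$, with $\xi$ space-time white noise and $\mathcal Z(0,\cdot)\equiv1$. For all $t,r>0$,
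$$\mathbb E\,e^{-r\mathcal Z(t,0)}=\tau_{(\delta)}[w_t],\qquad w_t(z)=\Gamma(-2z)(2r)^{2z}e^{t(z^3/3-z/12)}.$$
This also equals (1) with $w=w_t$.

I guessed the form of the series from the string expansion in [CL] and the half-space kernel in [IMS], which contains the same ratio of sines. The proof uses neither paper. It shows that $L$ and the series solve the same system of $2^n$ linear differential equations, with the same behaviour at $r=0$. I do not claim a termwise identification with the formula of [CL].

## 2. The series

### Convergence

Suppose $\Re z_i>0$. Cauchy's determinant gives $S(z)^2=\prod_i(2z_i)\det[1/(z_i+z_j)]$. Write $1/(z_i+z_j)=\int_0^\infty e^{-uz_i}e^{-uz_j}du$ and apply the Gram–Hadamard inequality. Since $T(z)=S(\tan\pi z)$, we get, for $0<\Re z_i<\frac12$,
$$|S(z)|\le\prod_i\Big(\frac{|z_i|}{\Re z_i}\Big)^{1/2},\qquad |T(z)|\le\prod_i\Big(\frac{|\sin2\pi z_i|}{\sin(2\pi\Re z_i)}\Big)^{1/2}.\tag{3}$$
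By Stirling's formula, in vertical strips and away from poles,
$$|w(x+iy)|\le Cr^{2x}e^{-\pi|y|}(1+|y|)^{-2(n+1)x-1/2}.\tag{4}$$
Hence the $k$th term of the series is at most $C^k/k!$, locally uniformly for complex $a$ near $(0,\infty)^n$. So the series of Theorem 1, which we denote $\tau(a;r)$, is real analytic in $a$. By Cauchy's theorem it does not depend on the contour.

Let $\hat z_i$ be $z$ with $z_i$ omitted. Partial fractions in $c$ give
$$S(z)\prod_i\frac{c-z_i}{c+z_i}=S(z)-\sum_i(-1)^{i-1}\frac{2z_i}{c+z_i}S(\hat z_i).\tag{5}$$
The coefficient of $1/c$ at infinity gives
$$\Big(\sum_iz_i\Big)S(z)=\sum_i(-1)^{i-1}z_iS(\hat z_i).\tag{6}$$
If $x_\infty=\delta$, then (4) implies
$$\int_{\mathcal C}(1+|z|)e^{\pi|\Im z|}|w(z)|\,|dz|<\infty.\tag{7}$$
By (3), (6) and (7), we may differentiate $\tau$ in $r$ under the integrals, and $\partial_r\tau$ is real analytic in $a$.

### A residue rule

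Write $\langle f\rangle_{\mathcal C}=\tau_{\mathcal C}[fw]$ and
$$\rho(x,z)=\frac{(x-z)\sin\pi(x-z)}{(x+z)\sin\pi(x+z)}.$$
Let $f$ be meromorphic and bounded at infinity in the strip. Suppose $\mathcal C'$ lies to the right of $\mathcal C$, and the poles of $fw$ between them are simple and form a finite set $P$. Move the variables one at a time. Since $\rho(x,x)=0$, each pole is used at most once, and
$$\langle f\rangle_{\mathcal C}=\sum_{U\subseteq P}\ \prod_{x\in U}(-\operatorname{Res}_x fw)\prod_{\{x,x'\}\subseteq U}\rho(x,x')\ \Big\langle f\prod_{x\in U}\rho(x,\cdot)\Big\rangle_{\mathcal C'}.\tag{8}$$

### The Pfaffian form

Let $\mu$ be the measure $w(z)dz/(2\pi i)$ on $\mathcal C$ plus a unit mass at $0$. Put
$$\mathsf s(z,z')=\frac{z-z'}{z+z'},\qquad \mathsf t(z,z')=\frac{\sin\pi(z-z')}{\sin\pi(z+z')},$$
both defined to be $0$ at $(0,0)$. Schur's Pfaffian identity and $\rho(z,0)=1$ give
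$$\tau=\sum_{p\ge0}\frac1{(2p)!}\int\operatorname{Pf}[\mathsf s(z_i,z_j)]\operatorname{Pf}[\mathsf t(z_i,z_j)]\,d\mu^{\otimes2p}.$$
The mass at $0$ supplies the terms with odd $k$.

Expand the first Pfaffian over its $(2p)!/(2^pp!)$ matchings, which contribute equally. Write $\mathsf s(z,z')=\int_0^\infty(z-z')e^{-x(z+z')}dx$. By antisymmetry of the second Pfaffian, we may replace $z-z'$ by $-2z'$. Integrating over the $z_i$ now gives (1), because $\mathsf k(x,y)=\iint\mathsf t(z,z')e^{-xz-yz'}d\mu\,d\mu$. Fubini's theorem applies by (7) and the bound $|\mathsf t(z,z')|\le Ce^{\pi|\Im z|+\pi|\Im z'|}$.

## 3. Proof of Theorem 1

Both $L$ and $\tau$ are real analytic on $(0,\infty)^n$. We may therefore assume that the $a_j$ are distinct and $\sum a_j<\delta$.

For $J\subseteq\{1,\dots,n\}$ and a parameter vector $b$, define
$$b_J=\sum_{j\in J}b_j,\qquad \Pi(b)=\prod_{i\le j}\Gamma(b_i+b_j),\qquad q(x)=\prod_{j\in J}\frac{x+b_j}{x-b_j},\qquad q_j=\operatorname{Res}_{b_j}q,$$
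$$c_0=\frac1{2\prod_i(b_i-\frac12)},\qquad c_j=\frac1{(2b_j-1)(2b_j-2)\prod_{i=1}^n(b_i+b_j-1)\prod_{i\ne j}(b_i-b_j)}.$$
Let $\sigma_Ub$ be $b$ with the signs of the coordinates in $U$ reversed. Let $e_j$ be the standard basis vectors, and put $a^J=a+\sum_{j\notin J}e_j$.

**Proposition 4.** Let $f=L$ or $f=\tau$. For every $J$, at $b=a^J$,
$$(2b_J-r\partial_r)f(b)=r\,q(-\tfrac12)c_0f(b)+\sum_{j\in J}q_jf(b+e_j)-r^2\sum_{j\notin J}q(-b_j)c_jf(b-e_j),\tag{9}$$
and, as $r\downarrow0$,
$$f(b;r)=\sum_{U\subseteq J}\frac{\Pi(\sigma_Ub)}{\Pi(b)}\,r^{2b_U}+O(r^{2\delta}).\tag{10}$$

*The proposition implies Theorem 1.* Put $D_J(r)=L(a^J;r)-\tau(a^J;r)$. We have $a^J+e_j=a^{J\setminus\{j\}}$ for $j\in J$, and $a^J-e_j=a^{J\cup\{j\}}$ for $j\notin J$. Thus (9) is a closed system
$$rD'=(M_0+rM_1+r^2M_2)D.$$
The matrix $M_0$ is triangular with respect to inclusion, with diagonal entries $2\sum_{j\in J}a_j\in[0,2\delta)$. Choose a norm for which $\|M_0\|<2\delta$. By Gronwall's inequality and (10),
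$$\|D(r)\|\le C_r\,r_0^{-\|M_0\|}\|D(r_0)\|\longrightarrow0\qquad(r_0\downarrow0).$$
So $D=0$. The component $J=\{1,\dots,n\}$ is the theorem. ∎

### 3.1. Proof of Proposition 4 for $\tau$

**The expansion.** Move $\mathcal C$ to $(\delta)$ using (8). The poles crossed are $b_j$ for $j\in J$. We have
$$-\operatorname{Res}_{b_j}w=r^{2b_j}\frac{\Gamma(-2b_j)}{\Gamma(2b_j)}\prod_{i\ne j}\frac{\Gamma(b_i-b_j)}{\Gamma(b_i+b_j)},\qquad \rho(x,z)=\frac{\Gamma(x+z)\Gamma(-x-z)}{\Gamma(x-z)\Gamma(z-x)}.$$
So the prefactor of the term $U$ is $r^{2b_U}\Pi(\sigma_Ub)/\Pi(b)$. The remaining bracket is $1+O(r^{2\delta})$ by (3) and (4). This proves (10).

**Two auxiliary functions.** After clearing denominators, both sides of (9) are real analytic on the connected set where $b_j>0$ for $j\in J$ and $b_j>1$ for $j\notin J$. It therefore suffices to prove (9) for distinct $b_j>2$.

Fix $\frac38<\delta_-<\delta<\delta_+<\frac12$ and define
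$$u_\pm(c)=\Big\langle\frac{c-z}{c+z}\Big\rangle_{(\delta_\pm)},\qquad v_\pm(c)=\Big\langle\frac{\sin\pi(c-z)}{\sin\pi(c+z)}\Big\rangle_{(\delta_\pm)}.$$
The function $u_\pm$ is holomorphic off the line $\Re c=-\delta_\pm$. The function $v_\pm$ is $1$-periodic and holomorphic off the integer translates of that line. At a fixed positive distance from these lines,
$$|u_\pm(c)|\le C(1+|c|)^{1/2},\qquad |v_\pm(c)|\le Ce^{\pi|\Im c|}.\tag{11}$$
For the first bound, use (3), (5) and $|z/(c+z)|\le C|z|^{1/2}(1+|c|)^{1/2}$. For the second, substitute $\tan\pi c$ and $\tan\pi z_i$ in (5). The coefficient becomes $2\sin\pi z_i\cos\pi c/\sin\pi(c+z_i)$, which is $O(e^{\pi|\Im z_i|+\pi|\Im c|})$. Together, (4) and (11) justify all the contour shifts below.

Put
$$A(x)=2x\,w(x),\qquad B(x)=\frac{\sin2\pi x}{\pi}w(x),\qquad R(x)=\frac{r^2}{2x(2x-1)\prod_j(b_j-x)(b_j-1+x)}.$$
The functional equations of $\Gamma$ give
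$$A(0)=-1,\qquad A(1-x)B(x)=R(x),\qquad A(1-x)=R(x)A(-x),\tag{12}$$
as well as $\operatorname{Res}_{1/2}A=rc_0$ and $\operatorname{Res}_{1-b_j}R=r^2c_j$. For $\Re x=\delta$, rule (8) with the single pole $z=x$ gives
$$u_-(-x)-u_+(-x)=A(x)v_+(x),\tag{13}$$
$$v_-(1-x)=v_-(-x)=v_+(-x)+B(x)u_+(x).\tag{14}$$

**One integral, evaluated in two ways.** Let $Q(x)=q(-x)=1-\sum_{j\in J}q_j/(x+b_j)$, and set
$$\mathcal I=\int_{(\delta)}Q(x)A(x)v_-(x)\,dx.$$
For $\Re x=\delta$, the contour defining $v_-(x)$ can be moved to $(\delta)$. Integrating (6) and (5) against $T\prod w$ and summing over $k$ gives
$$\int_{(\delta)}Av_-\,dx=r\partial_r\tau(b),\qquad \int_{(\delta)}\frac{Av_-}{x+b_j}\,dx=\tau(b)-\tau(b+e_j).$$
Since $\sum_{j\in J}q_j=2b_J$,
$$\mathcal I=(r\partial_r-2b_J)\tau(b)+\sum_{j\in J}q_j\tau(b+e_j).\tag{15}$$

For the second evaluation, move the contour of $\mathcal I$ to $(1-\delta)$. The only pole is at $x=\frac12$, where $v_-(\frac12)=\tau(b)$. Substitute $x\to1-x$ and use (14) and (12):
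$$\mathcal I+rc_0Q(\tfrac12)\tau(b)=\int_{(\delta)}Q(1-x)R(x)\big[A(-x)v_+(-x)+u_+(x)\big]dx.$$
The bracket vanishes at $x=0$, because $A(0)=-1$ and $v_+(0)=u_+(0)=\langle-1\rangle_{(\delta_+)}$. It therefore cancels the pole of $R$ there, and we may move the contour to $(-\delta)$.

On $(-\delta)$ the bracket equals $u_-(x)$, by (13). This function is holomorphic for $\Re x\le-\delta$. Closing the contour to the left collects the poles $x=1-b_j$:
$$\mathcal I=-rc_0Q(\tfrac12)\tau(b)+r^2\sum_jQ(b_j)c_j\,u_-(1-b_j).$$
Finally, $u_-(1-b_j)=\tau(b-e_j)$, and $Q(b_j)=0$ for $j\in J$. Comparing with (15) proves (9). ∎

### 3.2. Proof of Proposition 4 for $L$

Let $b=a^J$. The $2n$ numbers $\pm b_j$ are distinct modulo $\mathbb Z$, none is a half-integer, and $b_j<\frac32$. Define
$$I(\lambda;b)=\frac{r^{\sum_i(b_i-\lambda_i)}}{n!\,\Pi(b)}\ \frac{\prod_{i,j}\Gamma(\lambda_i+b_j)\Gamma(\lambda_i-b_j)}{\prod_{i\ne j}\Gamma(\lambda_i-\lambda_j)\prod_{i<j}\Gamma(\lambda_i+\lambda_j)}.$$

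We use the point-to-half-line contour formula of Bisi and Zygouras ([BZ]; [B, §2.2.2]), with all $\beta_j=\beta$. Place an $n\times n$ square of independent weights to the left of our triangle, with $1/W\sim\mathrm{Gamma}(b_i+\beta,1)$ in row $i$. Let $Z^\beta$ be the partition function from the corner $(1,1)$ of the square to the terminal line of the triangle. Their formula states that
$$\mathbb E\,e^{-r\beta^nZ^\beta}=\int_{(3/2)^n}I(\lambda;b)\prod_i\frac{g_\beta(\lambda_i)}{g_\beta(b_i)}\,d\lambda,\qquad g_\beta(x)=\Big(\frac{\Gamma(\beta+x)}{\Gamma(\beta)\beta^x}\Big)^n.\tag{16}$$

As $\beta\to\infty$, we have $\beta W\to1$ in probability for each weight in the square. A path leaving the square in row $i$ uses $n+i-1$ of these weights. Hence $\beta^nZ^\beta\to Z_n$ in law, and the left side of (16) tends to $L(b;r)$.

**A residue series.** Let $\Lambda=\bigcup_j(\pm b_j+\mathbb Z)$. Let $\mathcal R[\Phi]$ be the sum of the iterated residues of $\Phi$ over $\Lambda^n$. We apply it only to entire functions divided by $\prod_{i,j}\sin\pi(\lambda_i-b_j)\sin\pi(\lambda_i+b_j)$, so the order of the residues is irrelevant. We claim that
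$$L(b;r)=\mathcal R[I(\cdot\,;b)].\tag{17}$$

Let $K$ be a large half-integer and take $\beta=2K$. Move every contour in (16) to $(-K)$, writing the residues as integrals over small circles of fixed radius. For any $\eta>0$ and $|x|\le3K$, Stirling's and the reflection formulas give
$$\Big|\log|\Gamma(x+iy)|-x\log K+\tfrac\pi2|y|\Big|\le C_\eta K+\eta|y|$$
at a fixed distance from the poles. The resulting upper bound on $1/|\Gamma|$ also holds near the poles.

Apply this with $\lambda_i=x_i+iy_i$, using $\sum_{i<j}|y_i\pm y_j|\le(n-1)\sum_i|y_i|$. On all these contours, the integrand is bounded by
$$\exp\Big((n+1)\log K\sum_ix_i+CK-\sum_i|y_i|\Big).$$
There are $O(K^n)$ terms in which some variable lies on $(-K)$, so their total tends to $0$.

The same estimate, with $m$ in place of $K$, bounds a residue of $I$ with $\min\lambda_i=-m\le-2$ by $C^mm^{-(n+1)m}$. Also $g_\beta(x)\to1$, and $|g_\beta(x)|\le C^{1+|x|}$ on $[-\beta/2,\frac32]$. Dominated convergence proves (17). The series converges absolutely and locally uniformly in $r$, even with polynomial factors in $\lambda$ inserted.

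**The expansion.** A residue vanishes if two variables use poles with the same index $j$. Indeed, their difference is then an integer, or their sum is a nonpositive integer. So only the permutations of $\sigma_Ub-\mathbf m$, with $\mathbf m\in\mathbb Z_{\ge0}^n$, contribute.

Such a point carries the power $r^{2b_U+|\mathbf m|}$. The exponent is at least $1$ unless $\mathbf m=0$ and $U\subseteq J$. In that case the $n!$ permutations together contribute $r^{2b_U}\Pi(\sigma_Ub)/\Pi(b)$. This proves (10).

**The relation.** Define
$$p(x)=\prod_{j\in J}(x+b_j)\prod_{j\notin J}(x-b_j),\qquad \Phi_i(\lambda)=\frac{I(\lambda;b)\,p(\lambda_i)}{\prod_{l\ne i}(\lambda_i-\lambda_l)}.$$
The denominator creates no poles, since $I$ vanishes on $\lambda_i=\lambda_l$. Lagrange interpolation gives
$$\sum_i\Phi_i(\lambda)=\Big(2b_J+\sum_i(\lambda_i-b_i)\Big)I=(2b_J-r\partial_r)I.\tag{18}$$

Now consider the rational function
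$$h(x)=\frac r{(2x+1)\prod_j(x+b_j)}\prod_i\frac{\lambda_i+x}{\lambda_i-x-1}.$$
From $\Gamma(x+1)=x\Gamma(x)$ we get
$$I\,h(b_j)=I(\lambda;b+e_j),\qquad \operatorname{Res}_{-1/2}h=rc_0,\qquad I\operatorname{Res}_{-b_j}h=-r^2c_jI(\lambda;b-e_j),$$
$$-I\operatorname{Res}_{\lambda_i-1}(qh)=\frac{r\,q(\lambda_i-1)\,I}{\prod_j(\lambda_i+b_j-1)}\prod_{l\ne i}\frac{\lambda_l+\lambda_i-1}{\lambda_l-\lambda_i}=\Phi_i(\lambda-e_i).$$
Since $qh=O(x^{-2})$ at infinity, its residues sum to zero. Thus the right side of (9), with $I$ in place of $f$, equals $\sum_i\Phi_i(\lambda-e_i)$. By (18), the left side equals $\sum_i\Phi_i(\lambda)$.

Apply $\mathcal R$, which is invariant under integer shifts by absolute convergence. With (17), this gives (9). ∎

## 4. Proof of Theorem 2

For $b>0$ and real $y$,
$$\Re\Psi(b+iy)-\Psi(b)=\sum_{l\ge0}\frac{y^2}{(b+l)((b+l)^2+y^2)}\ge\tfrac12\log(1+y^2/b^2).$$
Integrating over $b\in[a-x,a+x]$ gives, for $0<x<a$,
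$$\Big|\frac{\Gamma(a-x-iy)}{\Gamma(a+x+iy)}\Big|\le\frac{\Gamma(a-x)}{\Gamma(a+x)}\Big(1+\frac{y^2}{4a^2}\Big)^{-x}.\tag{19}$$
In this section, $O_\ell(u)$ denotes a quantity bounded by $e^{C\ell^{3/2}}u$.

### Step 1: the limiting series

Let $d=1/\ell$ and $p_m=\sum_i\zeta_i^m$. For a polynomial $P$ in the $p_m$, set
$$[P]=\sum_{k\ge0}\frac1{k!}\int_{(d)^k}P\,\Omega\,d\zeta,\qquad \Omega=S(\zeta)^2\prod_i\frac{-e^{\zeta_i^3/3-s\zeta_i}}{2\zeta_i}.$$
By Cauchy's determinant, $[1]=\det(1-\mathrm{Ai}(x+y+s))_{L^2(\mathbb R_+)}$. This equals $F_1(s)$ by the Sasamoto–Ferrari–Spohn formula [FS]. Hence $[p_1]=-F_1'$ and $[p_1^2]=F_1''$.

Integrating the total derivative $\sum_i\partial_{\zeta_i}(\zeta_i^m\Omega)$ for $m=1$ and $m=3$ gives
$$[p_3-sp_1]=0,\qquad [p_5-sp_3+2p_1^2]=0.$$
Therefore
$$[p_5]=-s^2F_1'-2F_1''.\tag{20}$$

### Step 2: the smoothed distribution

Let $\gamma$ be Euler's constant. Let $Y$ be an independent centred Gumbel variable, so that $\mathbb P(Y\le y)=\exp(-e^{-y-\gamma})$. Then $H(s)=\mathbb P(X_n+2\varepsilon Y\le s)$ equals $L$ at $r=\exp(n\Psi(a)-\gamma-s/(2\varepsilon))$.

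For large $n$, Theorem 1 applies with $\mathcal C=(\varepsilon d)$. Substituting $z=\varepsilon\zeta$ gives $H=\sum_k\frac1{k!}\int_{(d)^k}\Omega_n\,d\zeta$, where
$$\Omega_n=S(\zeta)T(\varepsilon\zeta)\prod_i\frac{-\Gamma(1-2\varepsilon\zeta_i)\,e^{-2\gamma\varepsilon\zeta_i-s\zeta_i}}{2\zeta_i}\Big(\frac{\Gamma(a-\varepsilon\zeta_i)}{\Gamma(a+\varepsilon\zeta_i)}e^{2\Psi(a)\varepsilon\zeta_i}\Big)^n.$$

Let $s\ge-\ell-1$. We use (3), (19), and the bound $|\sin2\pi z|^{1/2}|\Gamma(1-2z)|\le C|z|^{1/2}$ for $0\le\Re z\le\frac14$. We also use that $(1+u/N)^{-N}$ decreases in $N$, with $N=n\varepsilon d\ge20$. These give
$$|\Omega_n|,\ |\Omega|\le\prod_im(\zeta_i),\qquad m(d+iy)=C\ell\,(1+y^2/\ell)^{-20}.$$
For $0\le j\le30$ we have $\int(1+|\zeta|)^jm\,|d\zeta|\le C\ell^{(3+j)/2}$. Summing over $k$ gives
$$H^{(j)}(s)=O_\ell(1)\qquad(0\le j\le30).\tag{21}$$

For $k\ge1$, put $E=k\sum_i(1+|\zeta_i|)^7$. If $\varepsilon E\le1$, then $\varepsilon|\zeta_i|\le\varepsilon^{6/7}$ for all $i$, and Taylor expansion gives
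$$\log\frac{\Omega_n}{\Omega}=\varepsilon^2\Big(\kappa p_5+\frac{\pi^2}3p_2+\frac{2\pi^2}3\sum_{i<j}\zeta_i\zeta_j\Big)+O(\varepsilon^3E).$$
The three terms come from the $n$th power, from $\Gamma(1-2\varepsilon\zeta)e^{-2\gamma\varepsilon\zeta}$, and from $T(\varepsilon\zeta)/S(\zeta)$, respectively. It follows that
$$\Big|\Omega_n-\Big(1+\varepsilon^2\big(\kappa p_5+\tfrac{\pi^2}3p_1^2\big)\Big)\Omega\Big|\le C\varepsilon^3E^3\prod_im(\zeta_i).$$
When $\varepsilon E>1$, the same inequality follows directly from the majorant.

Each derivative in $s$ inserts a factor $-p_1$. Summing over $k$ and using (20),
$$H^{(j)}=\Big(F_{1,n}+\frac{\pi^2}3\varepsilon^2F_1''\Big)^{(j)}+O_\ell(\varepsilon^3)\qquad(0\le j\le3).\tag{22}$$

### Step 3: removing the smoothing

Let $F(s)=\mathbb P(X_n\le s)$, and write $(U\star f)(s)=\int f(s-2\varepsilon x)U(x)\,dx$. Fix a smooth even function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define Schwartz functions $U,V$ by their Fourier transforms:
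$$\hat U(\omega)=\chi\Big(\frac\omega{2\log n}\Big),\qquad \hat V(\omega)=\frac{\hat U(\omega)}{\mathbb E\,e^{i\omega Y}}=\frac{\hat U(\omega)e^{i\gamma\omega}}{\Gamma(1-i\omega)}.$$
Then $U\star F=V\star H$.

We first compare $F$ with $U\star F$. The variable $\log Z_n$ has the independent summand $\log W_{11}$, whose density $g$ has $\hat g(\omega)=\Gamma(2a-i\omega)/\Gamma(2a)$. Both $\hat g$ and $\hat g'$ are $O(e^{-|\omega|})$. So $(1-\hat U)\hat g$ is $O(n^{-2})$ in $L^1$ and in the Sobolev space $H^1$. Hence $g-U*g$ is $O(n^{-2})$ in $L^\infty$ and in $L^1$, and
$$\|(F-U\star F)^{(j)}\|_\infty\le C\varepsilon^{-j}n^{-2}\qquad(j=0,1).\tag{23}$$

Next we expand $V\star H$. The moments of $V$ do not depend on $n$, and those of orders $0,1,2$ are $1,0,-\pi^2/6$. On the support of $\hat V$, Stirling's formula bounds each of its derivatives by a constant times $n^7$. Therefore $\int|x|^{28}|V|\,dx\le Cn^8$.

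Let $f=H$ or $f=H'$, so that $\|f\|_\infty\le C/\varepsilon$. For $s\ge-\ell$ and all real $u$,
$$f(s-u)=\sum_{i<28}f^{(i)}(s)\frac{(-u)^i}{i!}+O_\ell(\varepsilon^{-1}|u|^{28}).$$
For $|u|\le1$ this is Taylor's theorem with (21). For $|u|>1$, bound each term separately. Put $u=2\varepsilon x$ and integrate against $V$. Since $\varepsilon^{27}n^8=O(\varepsilon^3)$,
$$V\star f=f-\frac{\pi^2}3\varepsilon^2f''+O_\ell(\varepsilon^3).$$
Insert (22). The terms containing $\pi^2/3$ cancel, and (23) then gives (2).

### Step 4: uniformity in $s$

The Painlevé representation [TW] gives the standard tail bounds $F_1^{(j)}(-x)=O(e^{-cx^3})$ as $x\to\infty$, for $j=0,1,2$. It also shows that $F_1'$ and $F_1''$ decay rapidly at $+\infty$.

Take $\ell=C_0(\log n)^{1/3}$, with $C_0$ large enough that $|F_{1,n}|\le1/n$ on $(-\infty,-\ell]$. Use (2) for $s\ge-\ell$, and $0\le F(s)\le F(-\ell)$ for $s<-\ell$. This proves the uniform bound.

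Finally, $s^2F_1'+2F_1''$ is bounded. It is not identically zero, since $e^{-s^3/6}$ is not integrable. The distance to $F_1$ therefore has exact order $\varepsilon^2\asymp n^{-2/3}$. ∎

## 5. Proof of Theorem 3

We use the intermediate disorder limit of Alberts, Khanin and Quastel [AKQ], in its version for weights whose law depends on $n$ (see also the invariance principle for polynomial chaos in [CSZ]). Suppose that for each $n$ the weights are i.i.d. with mean $1$, variance asymptotic to $\frac12\sqrt{t/n}$, and uniformly bounded kurtosis. Then the average over paths of the product of the weights converges in law to the continuum point-to-line partition function at time $t$. By time reversal, this limit has the law of $\mathcal Z(t,0)$.

Take all $a_j=a=\sqrt{n/t}$. The weights $(2a-1)W_{ij}$ have mean $1$, variance $1/(2a-2)$, and kurtosis tending to $3$. Hence
$$2(a-\tfrac12)^nZ_n\Rightarrow\mathcal Z(t,0).$$

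Apply Theorem 1 on the line $(\delta)$, with $r$ replaced by $2r(a-\frac12)^n$. We have
$$n\big(\Psi(a)-\log(a-\tfrac12)\big)\to\frac t{24},\qquad n\Psi''(a)\to-t.$$
Also $n\Psi^{(4)}(a+z)\to0$ locally uniformly in $z$. Therefore $w(z)\to w_t(z)$ pointwise.

By (19) and Bernoulli's inequality, for $z=\delta+iy$ and large $n$,
$$|w(z)|\le C|\Gamma(-2z)|\Big(1+\frac{ty^2}{4n}\Big)^{-n\delta}\le\frac{C|\Gamma(-2z)|}{1+\delta ty^2/4}.$$
Together with (3), this gives dominated convergence of the whole series. The weight $w_t$ satisfies (7), so the derivation of (1) in Section 2 applies unchanged. ∎
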